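# Constant-treewidth embeddings of minor-free metrics, and efficient approximation schemes for location problems and Steiner tree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every edge-weighted graph excluding a fixed minor has a constant-size family of dominating host graphs of constant treewidth with the following property. For every vertex and every scale, almost all hosts nearly preserve the distances from that vertex at that scale. From this and its one-scale version we derive deterministic efficient approximation schemes for $k$-median, $k$-means, facility location with arbitrary opening costs, and Steiner tree. For the first three problems no efficient scheme was known even in planar graphs. We also settle the question of Benedito, Melo and Pedrosa on Multiple Allocation $k$-Hub Center.

## 1. Results

Benedito, Melo and Pedrosa [1] approximate a hub location problem in graphs of bounded treewidth. They extend this to planar networks only for unit lengths, with both the number of hubs and the radius as parameters. The obstacle is common to location problems: treewidth algorithms are hard to transfer to weighted planar networks when the number of facilities is unbounded. This paper gives such a transfer.

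Throughout, $h\ge5$ is fixed. The graph $G=(V,E)$ is connected and $K_h$-minor-free, with $n\ge2$ vertices, positive rational edge lengths and shortest-path metric $d$. Input data are scaled to integers, and $0<\varepsilon\le 1/2$. Implicit constants may depend on $h$. We write $\mathrm{poly}$ for a polynomial in the input size whose degree is independent of $\varepsilon$ and $k$. An *EPTAS* is a $(1+\varepsilon)$-approximation running in time $g(\varepsilon)\cdot\mathrm{poly}$.

All our algorithms are deterministic. Probabilities refer to a uniform choice from a short list, and the algorithms try the whole list.

A *host* is an edge-weighted graph $H$ with $V\subseteq V(H)$ and $d_H\ge d$ on $V$. Given $\delta$, it *preserves* $(v,R)$ if
$$d_H(v,u)\le d(v,u)+\delta R\qquad\text{for all }u\in V\text{ with }d(v,u)\le R .$$

**Theorem 1 (embedding).** For $0<\delta\le1/2$ there is $K=2^{O(\delta^{-1}\log\delta^{-1})}$ such that, in time $2^{O(K)}\mathrm{poly}$, one can compute a list of at most $K$ hosts of treewidth at most $K$. For every $v\in V$ and every $R\ge0$, at least a $1-\delta$ fraction of these hosts preserve $(v,R)$.

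In particular, every pair of vertices has stretch at most $1+\delta$ in a $1-\delta$ fraction of the hosts.

**Theorem 2 (location).** Fix an integer $p\ge1$. Given facilities $F\subseteq V$, opening costs $f\ge0$, client weights $w\ge0$ and an integer $k\ge 1$, there is an EPTAS for minimizing
$$\operatorname{cost}(S)=\sum_{x\in S}f(x)+\sum_{v\in V}w(v)\,d(v,S)^p\qquad(\emptyset\ne S\subseteq F,\ |S|\le k).$$
It runs in time $2^{2^{(1/\varepsilon)^{O(p)}}}\mathrm{poly}$.

This covers $k$-median, $k$-means and non-uniform facility location. The number $k$ is part of the input and is never exceeded.

**Theorem 3 (Steiner tree).** Steiner tree has an EPTAS on $K_h$-minor-free graphs, with running time $2^{2^{O(1/\varepsilon)}}\mathrm{poly}$.

In Multiple Allocation $k$-Hub Center we are given demands $D\subseteq V^2$. We choose a set $S\subseteq F$ of at most $k$ hubs to minimize $\max_{(a,b)\in D}\min_{x\in S}\,(d(a,x)+d(x,b))$.

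**Theorem 4 (hub center).**

- **(a)** Value $(1+\varepsilon)\mathrm{OPT}$ with $k$ hubs can be achieved in time $(k/\varepsilon)^{O(k/\varepsilon^h)}\mathrm{poly}$.
- **(b)** Value $(2+\varepsilon)\mathrm{OPT}$ with $(1+\varepsilon)k$ hubs can be achieved in time $2^{(1/\varepsilon)^{O(1)}}\mathrm{poly}$. For $k$-center and $k$-supplier, $2+\varepsilon$ improves to $1+\varepsilon$.
- **(c)** A $(2-\varepsilon)$-approximation is NP-hard on unweighted graphs of treewidth 2, even when $F=V$.

### Best previous results

The following are the strongest earlier results I am aware of.

**$k$-median and $k$-means.** Local search gives a scheme with running time $n^{(1/\varepsilon)^{O(1)}}$ in minor-free graphs [2]. For planar $k$-median this was improved to $\tilde O((k/\varepsilon)^{(1/\varepsilon)^{O(1)}}n)$ [3]. Cohen-Addad, Pilipczuk and Pilipczuk [4] asked for efficient schemes. In planar graphs they obtained one for uniform opening costs, and one for $k$-median that opens $(1+\varepsilon)k$ facilities.

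**Non-uniform facility location.** Planar graphs have a scheme with running time $n^{2^{O(\varepsilon^{-2}\log(1/\varepsilon))}}$ [5]. For minor-free graphs, the known scheme takes quasi-polynomial time [6].

**Steiner tree.** Planar graphs have an EPTAS [7]. The first polynomial-time scheme for minor-free graphs is due to Le [8]. It is randomized, and the exponent of $n$ grows with $1/\varepsilon$.

**Embeddings.** Le [8] achieves expected stretch $1+\varepsilon$ with treewidth $O(\log n/\varepsilon)$, and logarithmic treewidth is necessary for expected stretch [9]. At the single scale $R=\operatorname{diam}G$, Filtser and Le [10] obtained the guarantee of Theorem 1 with treewidth $O(\delta^{-2}\log n\,(\log\log n)^2)$. Constant treewidth at that scale was known for planar [11] and apex-minor-free graphs [12].

**Centers and hubs.** A bicriteria EPTAS for planar $k$-center is given in [11]. The paper [1] gives a $(2+\varepsilon)$-approximation for hub center parameterized by treewidth, and asks whether $1+\varepsilon$ is possible. By Theorem 4(c) it is not, unless P = NP. Theorem 4(a) improves the planar result of [1] from $2+\varepsilon$ to $1+\varepsilon$, allows edge lengths and removes the radius parameter.

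### Sources of ideas

Weak coloring orders on clusters were used by Bourneuf and Pilipczuk [13]. Making each vertex responsible for a few short paths follows Dvořák and Lahiri [14]. Combining widely separated scales is familiar from tree covers. Section 5 adapts the treatment of badly cut clients and centers that Cohen-Addad, Feldmann and Saulpic [15] developed for doubling metrics.

## 2. Tools

We use four published results on $K_h$-minor-free graphs.

**Fact A (shortcut partitions [12, Theorem 1.2 and its construction]).** There is an integer $\kappa=\kappa(h)$ with the following property. For any $\rho>0$, one can partition $V$ in polynomial time into connected clusters of diameter at most $\rho$. Let $Q$ be the unweighted graph obtained by contracting the clusters. For all $u,v$, their clusters are joined in $Q$ by a path $\pi(u,v)$ with at most $\kappa\lceil d(u,v)/\rho\rceil$ edges. Each cluster on $\pi(u,v)$ contains a vertex of a shortest $u$–$v$ path.

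Such a path can be found by breadth-first search among the eligible clusters.

For a linear order on the vertices of an unweighted graph, let $\mathrm{WR}_s(x)$ be the set of vertices $y$ such that $y$ is the least vertex of some $x$–$y$ walk with at most $s$ edges.

**Fact B (weak coloring numbers [16]).** One can compute in polynomial time an order with $|\mathrm{WR}_s(x)|=O(s^{h-1})$ for all $x$ and all $s\ge1$.

**Fact C (deletion decomposition [17]).** For every $q\ge2$, one can partition the vertices in polynomial time into $q$ sets, such that deleting any one set leaves treewidth $O(q)$.

A *chop* of width $\Delta$ and offset $t$ acts on each component of the current graph. It takes the first vertex of the component as root and computes distances within the component. It then deletes the edges whose ends have different values of $\lfloor(\operatorname{dist}(\text{root},\cdot)+t)/\Delta\rfloor$.

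**Fact D (Klein–Plotkin–Rao [18]).** There is an integer $\gamma=\gamma(h)$ such that after $\gamma$ chops of width $\Delta$, with arbitrary offsets, every component has diameter at most $\gamma\Delta$ in the metric $d$.

The weighted form of Fact D follows from the unweighted one by subdividing edges. We also use two standard algorithms for graphs of treewidth $t$ [19]. A tree decomposition of width $O(t)$ can be found in time $2^{O(t)}\mathrm{poly}$, and Steiner tree can be solved exactly in time $t^{O(t)}\mathrm{poly}$.

## 3. One scale

**Lemma 5.** Given $\rho>0$ and an integer $L\ge2$, one can compute a set of *portals* $Z\subseteq V$, a graph $\Gamma$ on $Z$, and a *label* $W(v)\subseteq Z$ for each $v\in V$. They have the following properties, where $c=O(L^{h-1})$ depends only on $L$ and $h$.

- **(a)** Each $W(v)$ is a clique of $\Gamma$ of size at most $c$. Each set $Y\subseteq Z$ spans at most $c|Y|$ edges of $\Gamma$.
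- **(b)** If $d(u,v)\le L\rho$, then some $z\in W(u)\cap W(v)$ satisfies $d(u,z)+d(z,v)\le d(u,v)+2\rho$.
- **(c)** For every $\delta\in(0,1)$ one can compute sets $X_1,\dots,X_q\subseteq Z$, where $q$ depends only on $L,\delta,h$. Both $q$ and the treewidth of each $\Gamma-X_j$ are at most $(L/\delta)^{O(1)}$. For uniform $j$, each portal lies in $X_j$ with probability at most $\delta/c$. Hence each label meets $X_j$ with probability at most $\delta$.

*Proof.* Apply Fact A. Choose one vertex in each cluster as its portal, and identify $V(Q)$ with $Z$. Since $Q$ is a minor of $G$, we can order it by Fact B. Put $s=4\kappa L$, and let $c$ be the bound on $|\mathrm{WR}_{2s}|$.

Let $W(v)$ be the set $\mathrm{WR}_s$ of the cluster of $v$. Join distinct portals $z,z'$ in $\Gamma$ when $z'\in\mathrm{WR}_{2s}(z)$.

(a) If $z'<z$ both lie in $W(v)$, concatenating their witnessing walks shows that $z'\in\mathrm{WR}_{2s}(z)$. Also $\mathrm{WR}_s\subseteq\mathrm{WR}_{2s}$, and every portal has at most $c$ smaller neighbors.

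(b) The least cluster on $\pi(u,v)$ lies in both labels. Its portal is within $\rho$ of a shortest $u$–$v$ path.

(c) For each $z'\in\mathrm{WR}_{2s}(z)$, including $z'=z$, fix a witnessing walk $P(z,z')$. For fixed $z$, these walks together have at most $c(2s+1)$ vertices.

Apply Fact C to $Q$ with $q=\lceil c^2(2s+1)/\delta\rceil$, obtaining $Y_1,\dots,Y_q$. Put $z$ in $X_j$ if some walk $P(z,z')$ meets $Y_j$. This happens for at most $c(2s+1)\le\delta q/c$ indices $j$.

Fix $j$. For $z'\notin X_j$, let $B(z')$ be the union of the walks $P(z,z')$ with $z\notin X_j$. It is a connected subgraph of $Q-Y_j$ containing $z'$. If $y\in B(z')$ then $z'\in\mathrm{WR}_{2s}(y)$, so each $y$ lies in at most $c$ of these subgraphs. If $z'<z$ are adjacent in $\Gamma-X_j$, then $z\in B(z)\cap B(z')$.

Take a tree decomposition of $Q-Y_j$ of width $O(q)$. In each bag, replace every $y$ by all $z'$ with $y\in B(z')$. By the properties just shown, the result is a tree decomposition of $\Gamma-X_j$ of width $O(cq)$. ∎

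Every clique lies in a bag. So adding any number of pairwise nonadjacent vertices to $\Gamma-X_j$, each joined to a subset of one label, raises the treewidth by at most one.

## 4. All scales: proof of Theorem 1

Put
$$N=\lceil3\gamma/\delta\rceil,\qquad M=\Big\lceil\tfrac3\delta\big(\log_2(7/\delta)+\log_2(32\gamma N)+2\big)\Big\rceil,\qquad L=2^M .$$
Let $q$ be given by Lemma 5(c). We build one host for each triple
$$\sigma\in\{0,\dots,M-1\},\qquad\tau\in\{0,\dots,N-1\}^\gamma,\qquad j\in\{1,\dots,q\}.$$
Its scales are $\rho_i=2^{(i-1)M+\sigma}$ for $i\ge0$. Note that $\rho_0<1$. Let $m$ be the least index with $\rho_m\ge2\operatorname{diam}G$.

### Nested partitions

We construct nested partitions $\mathcal P_0,\dots,\mathcal P_m$ of $V$ in which each part of $\mathcal P_i$ has diameter at most $\rho_i/2$. Every part $B$ has a representative $r_B\in B$. Let $\mathcal P_0$ consist of singletons, and let $\mathcal P_m=\{V\}$.

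For $0<i<m$, start from $G$ and perform $\gamma$ chops of width $\Delta_i=\rho_i/(4\gamma)$, with offsets $\tau_1\Delta_i/N,\dots,\tau_\gamma\Delta_i/N$. Form $\mathcal P_i$ by merging the parts of $\mathcal P_{i-1}$ whose representatives lie in the same component. By Fact D, each new part has diameter at most $\rho_i/4+\rho_{i-1}\le\rho_i/2$.

### The host

Create a node $x_B$ for each part $B$ at each level. At level 0, identify $x_{\{v\}}$ with $v$. Apply Lemma 5 with $\rho_i,L,\delta$, and call the results $Z_i,W_i,X_{i,j}$.

For each $A\in\mathcal P_{i+1}$ build a *level-$i$ gadget*. Its nodes are $x_A$, the nodes $x_B$ of the parts $B\in\mathcal P_i$ inside $A$, and a private copy of $Z_i\setminus X_{i,j}$. For each such $B$, add the following edges.

- Join $x_B$ to $x_A$ with length $\rho_{i+1}-\rho_i$.
- Join $x_B$ to the copy of each $z\in W_i(r_B)\setminus X_{i,j}$ with $d(r_B,z)\le\rho_{i+1}$. The length is the least multiple of $\rho_i$ strictly greater than $d(r_B,z)$.

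Discard isolated portal copies, and let $H$ be the union of the gadgets. The number of levels, and hence the size of $H$, is polynomial in the input size.

Map $x_B$ to $r_B$ and each portal copy to its original. Every edge is at least as long as the distance between the images of its ends. Thus $d_H\ge d$ on $V$.

By the remark after Lemma 5, each gadget has treewidth $(L/\delta)^{O(1)}$, since $x_A$ adds at most one more. The gadgets are glued in a tree pattern at the single nodes $x_B$. So $H$ has a tree decomposition of this width in which every bag lies inside one gadget. Both this width and the number $MN^\gamma q$ of hosts are $2^{O(\delta^{-1}\log\delta^{-1})}$.

Within its gadget, all edges at $x_A$ have the same length, so they are shortest paths. Since gadgets meet only at the nodes $x_B$, summing over levels gives
$$d_H(x_B,u)=\rho_i-\rho_0\qquad(u\in B\in\mathcal P_i).\tag{1}$$

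### Preservation

Fix $(v,R)$. If $R<1$, only $u=v$ is relevant. Otherwise let $i$ satisfy $\rho_i\le R<\rho_{i+1}$. The number $\lfloor\log_2(R/\rho_i)\rfloor$ is uniform on $\{0,\dots,M-1\}$. So with probability at least $1-\delta/3$,
$$7\rho_i/\delta\le R\le\rho_{i+1}/(32\gamma N).\tag{2}$$
Fix such a $\sigma$. If $i\ge m$, then (1) gives $d_H(v,u)\le2\rho_m\le\delta R$ for all $u$. Assume now that $i<m$.

We claim that the ball of radius $R$ around $v$ lies in one part $A\in\mathcal P_{i+1}$, except with probability $\delta/3$ over $\tau$. This is trivial if $i+1=m$. Otherwise consider the ball of radius $2R$. As long as none of its edges has been deleted, the root distances on it lie in an interval of length $4R<\Delta_{i+1}/N$. So at most one of the $N$ offsets of the next chop cuts it. It therefore survives all chops with probability at least $1-\gamma/N\ge 1-\delta/3$. It contains the representative of every part of $\mathcal P_i$ that meets the smaller ball, which proves the claim.

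Fix such a $\tau$, and let $v\in B\in\mathcal P_i$. We apply Lemma 5(c) throughout this construction with $\delta/3$ in place of $\delta$, which changes none of the bounds above. Then $W_i(r_B)$ avoids $X_{i,j}$ except with probability $\delta/3$ over $j$. Suppose it does.

Let $d(v,u)\le R$, with $u\in B'\in\mathcal P_i$. Then $d(r_B,r_{B'})\le d(v,u)+\rho_i\le L\rho_i$. Lemma 5(b) gives $z\in W_i(r_B)\cap W_i(r_{B'})$ with
$$d(r_B,z)+d(z,r_{B'})\le d(v,u)+3\rho_i\le\rho_{i+1}.$$
Both edges $x_Bz$ and $zx_{B'}$ are therefore present in the gadget of $A$. By (1) and (2),
$$d_H(v,u)\le d(v,u)+7\rho_i\le d(v,u)+\delta R .$$
The total failure probability is at most $\delta$. ∎

### Exact optimization in a host

**Lemma 6.** For each host $H$ above and any client weights, the problem of Theorem 2 with $d_H$ in place of $d$ can be solved exactly in time $2^{K^{O(1)}}\mathrm{poly}$.

*Proof.* Let $y$ be a node of a level-$i$ gadget, and let $u\in B\in\mathcal P_i$. A shortest $y$–$u$ path passes through $x_B$. Before reaching $x_B$ it uses only gadgets of level at least $i$, whose edge lengths are multiples of $\rho_i$. By (1), $d_H(y,u)+\rho_0$ is a multiple of $\rho_i$. Moreover, any two nodes of the gadget are within distance $4L\rho_i$.

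Consider a bag $\beta$ in this gadget and the vector $(d_H(y,S))_{y\in\beta}$ for a nonempty $S\subseteq V$. Its first entry has at most $n$ possible values. Each other entry differs from the first by one of $8L+1$ multiples of $\rho_i$. So we can compute a list of at most $n(8L+1)^{|\beta|}$ vectors that contains this vector for every $S$.

Call $\lambda:V(H)\to\mathbb Q_{\ge0}$ *valid* if its restriction to each bag is on that bag's list and every node $y$ is *justified*. This means that either $y\in F$ and $\lambda(y)=0$, or some neighbor $y'$ has $\lambda(y)=\lambda(y')+\operatorname{len}(yy')$.

For every nonempty $S\subseteq F$, the function $d_H(\cdot,S)$ is valid. Conversely, let $\lambda$ be valid and put $S=\lambda^{-1}(0)$. Edge lengths are positive, so following justifying neighbors shows that $\emptyset\ne S\subseteq F$ and $\lambda\ge d_H(\cdot,S)$.

It therefore suffices to minimize $f(\lambda^{-1}(0))+\sum_vw(v)\lambda(v)^p$ over valid $\lambda$ with at most $k$ zeros. We use dynamic programming on the tree decomposition. A state records the vector on the bag, the set of bag nodes already justified, and the number of forgotten zeros. A node may be forgotten only if it is justified, and its cost is charged at that moment. At a join, the vectors must agree, the justified sets are united, and the counts are added. ∎

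## 5. Location problems: proof of Theorem 2

It suffices to prove an improvement step.

**Lemma 7.** From any feasible solution $A$, one can compute within the time bound of Theorem 2 a feasible solution of cost at most $\mathrm{OPT}+(\varepsilon/4)\operatorname{cost}(A)$.

Start from a single facility $A_0$. After $t$ steps the cost is at most
$$(1+\varepsilon/2)\mathrm{OPT}+4^{-t}\operatorname{cost}(A_0).$$
After $O(\log(2+\operatorname{cost}(A_0)/\varepsilon))$ steps the last term is at most $\varepsilon/2$. Costs are integers, so Theorem 2 follows, including when $\mathrm{OPT}=0$.

*Proof of Lemma 7.* Implicit constants here depend on $p$. Let $\theta$ be a sufficiently small constant multiple of $\varepsilon$. Apply Theorem 1 with $\delta=\theta^{p+1}\le\theta^2$.

Let $S^*$ be an optimal solution. For $v\in V$, let $a(v)$ and $o(v)$ be nearest members of $A$ and $S^*$, at distances $\alpha(v)$ and $\omega(v)$ respectively.

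**The algorithm.** For each host $H$, *keep* client $v$ if $H$ preserves $(v,\alpha(v)/\theta)$. Otherwise *move* its weight to $a(v)$. Write $v'$ for its resulting position. Solve this instance in $H$ by Lemma 6, obtaining a solution $S_H$ of value $\mathrm{OPT}_H$. Return the solution $S_H$ of least true cost.

We have $d(v,S_H)\le d_H(v',S_H)+d(v,v')$. By convexity,
$$(x+y)^p\le(1+\theta)^{p-1}x^p+(1+1/\theta)^{p-1}y^p .$$
Each client is moved with probability at most $\delta$. Hence
$$\mathbb E\operatorname{cost}(S_H)\le(1+O(\theta))\,\mathbb E\,\mathrm{OPT}_H+O(\theta)\operatorname{cost}(A).\tag{3}$$

**A comparison solution.** To bound $\mathrm{OPT}_H$, first add $k-|S^*|$ dummy elements to $S^*$. Define an injection $\mu$ from $A$ into this $k$-element set, independently of $H$, as follows. If $a=a(o)$ for some $o\in S^*$, let $\mu(a)$ be such an $o$ closest to $a$. These values are distinct. Extend $\mu$ injectively to the rest of $A$, which is possible because $|A|\le k$.

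For $a\in A$, put $o=o(a)$ and
$$T(a)=\{\,o,\ a(o),\ \mu(a(o))\,\}.$$
In the sequence $a,\ o,\ a(o),\ \mu(a(o))$, each step is no longer than the previous one. So all of $T(a)$ is within distance $3\omega(a)$ of $a$.

Call $a$ *bad* if $d_H(a,x)>(1+\delta)d(a,x)$ for some $x\in T(a)$. This has probability at most $3\delta$. Let $B$ be the set of bad members of $A$, and put
$$S=(S^*\setminus\mu(B))\cup B .$$
Since $\mu$ is injective, $S$ has the following properties.

1. $|S|\le k$, and $\mathbb E f(S)\le f(S^*)+3\delta f(A)$.
2. Each $o\in S^*$ is missing from $S$ with probability at most $3\delta$.
3. For each $o\in S^*$, the set $S$ contains $a(o)$ or $\mu(a(o))$.

Every $a\in A$ either is bad, and so lies in $S$, or has stretch at most 2 to all of $T(a)$. By property 3, $T(a)$ meets $S$. So in *every* host,
$$d_H(a,S)\le6\,\omega(a)\qquad(a\in A).\tag{4}$$

**Connection costs.** Fix $v$, and write $a,\alpha,\omega$ for $a(v),\alpha(v),\omega(v)$. Note that $\omega(a)\le\alpha+\omega$. Whether $v$ is kept or moved, $d_H(v',a)\le2\alpha$. By (4), we always have
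$$d_H(v',S)\le8(\alpha+\omega).\tag{5}$$

With probability at least $1-10\delta$, the client $v$ is kept, $a$ is not bad, and both $o(v)$ and $o(a)$ lie in $S$. On this event there are two cases.

- If $\omega\le\alpha/\theta$, preservation gives $d_H(v,o(v))\le\omega+\theta\alpha$.
- Otherwise $\alpha<\theta\omega$. Going through $a$ gives $d_H(v,o(a))\le2\alpha+(1+\delta)(\alpha+\omega)\le(1+5\theta)\omega$.

Together with (5), this yields
$$\mathbb E\,d_H(v',S)^p\le\omega^p+O(\theta)(\alpha^p+\omega^p).$$
Sum over $v$ with weights $w(v)$. Using property 1 and $\mathrm{OPT}\le\operatorname{cost}(A)$, we get
$$\mathbb E\,\mathrm{OPT}_H\le\mathrm{OPT}+O(\theta)\operatorname{cost}(A).$$
Substituting into (3) proves the lemma. ∎

## 6. Steiner tree: proof of Theorem 3

Let $T$ be the set of terminals. View edges as continuous segments, and let $U(t)$ be the set of points within distance $t$ of $T$. Every component of $U(t)$ contains a terminal. Two terminals share a component exactly when they are linked by a chain of terminals with consecutive distances at most $2t$.

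Let $\nu(t)+1$ be the number of components. Then $\nu(t)$ counts the edges longer than $2t$ in a minimum spanning tree of the metric $(T,d)$. That tree has length at most $2\,\mathrm{OPT}$. Since $\nu$ is nonincreasing,
$$\sum_{\ell\in\mathbb Z}2^\ell\nu(2^\ell)\le2\int_0^\infty\nu(t)\,dt\le2\,\mathrm{OPT}.\tag{6}$$

Put $M=\lceil20/\varepsilon\rceil$ and try each $\sigma\in\{0,\dots,M-1\}$. In this section let
$$\rho_i=2^{(i-1)M+\sigma-1},\qquad\nu_i=\nu(\rho_i),\qquad\Lambda_i=2\rho_{i+1}.$$
We use the polynomially many levels $i\ge0$ with $\nu_i\ge1$.

Form $G_i$ by subdividing edges at the boundary of $U(\rho_i)$ and contracting each component of $U(\rho_i)$ to a terminal. This graph is $K_h$-minor-free and has $\nu_i+1$ terminals. For an edge set $J$, let $\operatorname{comp}(J)$ be the number of classes into which connectivity by $J$ divides these terminals. Define
$$\operatorname{val}_i(J)=\operatorname{len}(J)+\Lambda_i(\operatorname{comp}(J)-1),\qquad\Phi_i=\min_J\operatorname{val}_i(J).$$

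Any $J$ can be pruned, without increasing its value, to a forest whose leaves are terminals. In such a forest the terminal degrees sum to at most $2\nu_i$. Splitting it at terminals and branch vertices gives at most $2\nu_i$ paths.

**Step 1: $\mathbb E_\sigma\sum_i\Phi_i\le(1+4/M)\,\mathrm{OPT}$.**

Let $S^*$ be an optimal tree. Let $J$ be the image of $S^*\cap U(\rho_{i+1})$ in $G_i$, with dangling partial edges dropped. Its length is at most that of $S^*\cap(U(\rho_{i+1})\setminus U(\rho_i))$. Over all $i$, these lengths sum to at most $\mathrm{OPT}$.

Suppose $\operatorname{comp}(J)\ge2$. Then at least $\operatorname{comp}(J)$ components of $S^*\cap U(\rho_{i+1})$ contain a terminal. Each also reaches distance $\rho_{i+1}$ from $T$, because $S^*$ is connected. So each has length at least $\rho_{i+1}/2$ inside the annulus $U(\rho_{i+1})\setminus U(\rho_{i+1}/2)$.

The penalty term of $J$ is therefore at most four times the length of $S^*$ in this annulus. The annuli for different pairs $(i,\sigma)$ are disjoint, so averaging over $\sigma$ proves the claim.

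**Step 2: we can compute a pruned forest $J_i$ with $\operatorname{val}_i(J_i)\le\Phi_i+6\rho_i\nu_i$.**

Apply Lemma 5 to $G_i$ with $\rho=\rho_i$, $L=2^{M+1}$ and $\delta=1/L$. Thus $L\rho_i=\Lambda_i$. For each $j$, build a bipartite graph on $V(G_i)$ and a copy of $Z\setminus X_j$. Join $v$ to each $z\in W(v)\setminus X_j$ with length $d_{G_i}(v,z)$. This graph has treewidth $2^{O(M)}$.

We can minimize $\operatorname{val}_i$ exactly in this graph. Add a new terminal joined to every terminal with length $\Lambda_i$, solve Steiner tree, and delete the new terminal. Replacing edges by shortest paths maps the solution back to $G_i$ without increasing its value. Let $J_i$ be the best solution over all $j$, pruned.

To bound its value, split an optimal pruned forest of $G_i$ into at most $2\nu_i$ paths. Each has length at most $\Lambda_i$, since otherwise deleting it would lower the value. Consider a path with ends $u,v$.

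- If $W(u)$ avoids $X_j$, Lemma 5(b) replaces the path by two edges of the bipartite graph, at extra cost at most $2\rho_i$.
- Otherwise delete the path, at extra cost at most $\Lambda_i$. This has probability at most $1/L$.

The expected extra cost is at most $3\rho_i$ per path, which proves the claim.

**Step 3: assembling the tree.**

We maintain the following invariant: before level $i$, terminals in the same component of $U(\rho_i)$ are connected by what has been bought. It holds initially because $\rho_0<1/2$.

At level $i$, buy the segments of $G$ that correspond to $J_i$. Join each segment end lying in $U(\rho_i)$ to a nearest terminal, which is in the same component. These joins cost at most $2\rho_i\nu_i$ in total. The terminals now form at most $\operatorname{comp}(J_i)$ connected classes.

While two unconnected terminals are within distance $\Lambda_i$, buy a shortest path between them. This happens at most $\operatorname{comp}(J_i)-1$ times, and it establishes the invariant for level $i+1$.

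After the last level all terminals are connected, so the purchased set contains a Steiner tree of $G$. Its length is at most $\sum_i(\Phi_i+8\rho_i\nu_i)$. By Step 1 and (6), the average of this bound over $\sigma$ is at most $(1+20/M)\,\mathrm{OPT}\le(1+\varepsilon)\,\mathrm{OPT}$. ∎

## 7. Hub center: proof of Theorem 4

We try all polynomially many candidates $r=d(a,x)+d(x,b)$ and keep the best output of permitted size. So assume $r=\mathrm{OPT}$. The case $r=0$ is trivial.

Let $L$ be the least even integer with $L\ge6/\varepsilon$. Apply Lemma 5 with $\rho=r/L$.

A *token* is a pair $(z,t)$ with $z\in Z$ and $t\in\{0,\rho,\dots,(L+2)\rho\}$. A facility $x\in F$ *owns* it if $z\in W(x)$ and $d(x,z)\le t$. At most $c_1=c(L+3)$ tokens have their portal in any one label.

### Part (a)

A *certificate* for a demand $(a,b)$ consists of tokens $(z,t)$ and $(z',t')$ with $z\in W(a)$, $z'\in W(b)$ and
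$$d(a,z)+t+t'+d(z',b)\le r+6\rho .$$
A demand has at most $c_1^2$ certificates. By Lemma 5(b), a hub serving the demand at cost at most $r$ owns both tokens of some certificate. Conversely, a hub owning both tokens of a certificate serves it at cost at most $r+6\rho\le(1+\varepsilon)r$.

Maintain token sets $\Sigma_1,\dots,\Sigma_k$, initially empty. If some demand has no certificate contained in a single $\Sigma_i$, branch over an index $i$ and a certificate, and add that certificate to $\Sigma_i$. Abandon the branch if no facility owns all of $\Sigma_i$. When every demand is certified, output an owner of each $\Sigma_i$.

Each step enlarges a set, so the depth is at most $kc_1+1$. The branching factor is at most $kc_1^2$. Some branch keeps each $\Sigma_i$ inside the tokens of the $i$-th optimal hub, and this branch succeeds. ∎

### Part (b)

A *request* is a set of tokens whose portals all lie in one label. A set of facilities *covers* a request if some member owns one of its tokens.

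**Lemma 8.** If $k$ facilities can cover a given family of requests, then a cover of size at most $(1+\varepsilon)k$ can be found in time $2^{(1/\varepsilon)^{O(1)}}\mathrm{poly}$.

*Proof.* Discard tokens that have no owner. Let $S^*$ be a cover of size at most $k$, and let $U^*$ be the set of tokens it owns. Then $|U^*|\le c_1k$.

Compute a maximal family of disjoint requests. It has at most $|U^*|$ members. So its union $U$ has at most $c_1^2k$ tokens, and $U$ meets every request.

Call two tokens *adjacent* if their portals are equal or adjacent in $\Gamma$. Tokens in one request are pairwise adjacent. By Lemma 5(a), the number of adjacent pairs in $U^*\times U$ is at most $c_2k$, for some $c_2=L^{O(1)}$.

Apply Lemma 5(c) with $\delta=\varepsilon/(c_1^2+c_2)$. For a given $j$, call a token *dead* if its portal is in $X_j$, and *live* otherwise. Open an owner of every dead token of $U$, and remove the requests containing these tokens. Then find a smallest set of facilities that covers the remaining requests through live tokens.

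In this last problem we select facilities and live tokens. Each request must contain a selected token, and each selected token must have a selected owner. The incidence graph of facilities, live tokens and requests has treewidth $(L/\delta)^{O(1)}$: replace each portal of $\Gamma-X_j$ by its tokens, and attach facilities and requests to cliques. So a dynamic program with a constant number of states per bag vertex solves it exactly.

Every remaining request contains a live token of $U$. Hence one feasible solution consists of $S^*$ together with an owner of each token of $U$ that is adjacent to a dead token of $U^*$. The expected total number of opened facilities is therefore at most $k+\delta(c_1^2+c_2)k=(1+\varepsilon)k$. ∎

For $k$-center or $k$-supplier, let $r$ be the optimal radius. Give client $v$ the request
$$\{(z,t):z\in W(v),\ d(v,z)+t\le r+3\rho\}.$$
By Lemma 5(b), an optimal solution covers these requests. Any cover has radius at most $r+3\rho$.

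For hub center, we build one request for each demand $(a,b)$. Let
$$E_{ab}=\{x\in F:d(a,x)+d(x,b)\le r\}.$$
For $x,y\in E_{ab}$, possibly equal, adding their two inequalities shows that some $e\in\{a,b\}$ has $d(x,e)+d(e,y)\le r$. Let $P_{xy}$ be the walk $\pi(x,e)$ followed by $\pi(e,y)$, in the ordered graph $Q$ from the proof of Lemma 5. It has at most $2\kappa L=s/2$ edges.

Start with $Y=E_{ab}$. While $Y\neq\emptyset$, do the following.

1. Let $z$ be the least cluster on any walk $P_{xy}$ with $x,y\in Y$. Say it lies on $P_{x_0y_0}$.
2. Add the token $(z,\,r/2+\rho)$ to the request, and remove its owners from $Y$.

For every $x$ in the current set $Y$, following $P_{xx_0}$ and then $P_{x_0y_0}$ up to $z$ shows that $z\in W(x)$.

The cluster of $z$ contains a vertex $g$ on a shortest path from $e$ to $x_0$ or to $y_0$. Consequently
$$d(x_0,g)+d(g,y_0)\le r\qquad\text{and}\qquad d(a,g)+d(g,b)\le r .$$
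By the first inequality, $x_0$ or $y_0$ owns the new token, so the process terminates. All chosen portals lie in the label of a facility removed last, so the result is a request. Every member of $E_{ab}$ covers it.

By the second inequality, any owner of the token serves $(a,b)$ at cost at most
$$r+2\rho+2(r/2+\rho)=2r+4\rho\le(2+\varepsilon)r .$$
An optimal solution covers all the requests, so Lemma 8 completes the proof. ∎

Both relaxations for hub center in (b) are necessary unless P = NP. With only $k$ hubs, a factor below 3 is NP-hard on planar graphs [1]. For the other relaxation, take a unit star with $F$ its set of leaves, and with the edges of an arbitrary graph on the leaves as demands. Vertex covers have value 2, and all other nonempty hub sets have value 4. Vertex cover is APX-hard, so for small $\varepsilon$ a factor below 2 is NP-hard even with $(1+\varepsilon)k$ hubs.

### Part (c)

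Take a 3-SAT formula with $m$ clauses of three literals each. Create one common vertex $o$ and a vertex $t_C$ for each clause $C$. For each literal occurrence $\ell$ in $C$, add a path
$$t_C-y_\ell-u_\ell-x_\ell-o$$
with unit lengths. Deleting $o$ leaves a forest, so the treewidth is 2.

Put $F=V$ and $k=3m$. The demands are all pairs $(t_C,t_C)$, all pairs $(u_\ell,u_\ell)$, and all pairs $(x_\ell,x_{\ell'})$ with $\ell,\ell'$ complementary.

Suppose the formula is satisfiable. Choose one true occurrence in each clause. Open $y_\ell$ for the chosen occurrences and $x_\ell$ for all others. Every demand then has cost 2.

Conversely, suppose a solution has value below 4. The graph is bipartite and both ends of each demand lie on the same side, so the value is even and hence at most 2. Each of the $3m$ disjoint triples $\{y_\ell,u_\ell,x_\ell\}$ then contains exactly one hub, and there are no other hubs.

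The demand $(t_C,t_C)$ forces some $y_\ell$ with $\ell\in C$ to be open. The demand $(x_\ell,x_{\ell'})$ forces $x_\ell$ or $x_{\ell'}$ to be open, so $y_\ell$ and $y_{\ell'}$ are not both open. Thus the literals with $y_\ell$ open are consistent and satisfy every clause.

It is therefore NP-hard to distinguish value 2 from value at least 4. ∎
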